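\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{LEM}{Lemma}
\newtheorem{OP}{Open Problem}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\wid}{width}

\begin{document}

\title{The limit shapes of oriented percolation and the contact process have no corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $k\ge2$ the limit shape of the supercritical contact process on $\Z^k$, and that of supercritical oriented site percolation on $\Z^{k+1}$, has no vertex. The shape therefore has a $C^1$ boundary when $k=2$, and is not a polytope for any $k\ge 2$. The proof applies to general oriented i.i.d.\ environments that satisfy a shape theorem, and needs no estimate on fluctuations. We also identify the directions in which the chemical distance of the half-orthant model is asymptotically the $\ell_1$ distance. This answers a question of Beaton, Holmes and Huang, and the answer in two dimensions differs from that in higher dimensions.
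\end{abstract}

\section{Introduction and main results}

An \emph{oriented environment} in $k$ space dimensions consists of a finite set of steps $\mc N\subset\Z^k$ and i.i.d.\ random subsets $\omega_{x,t}\subset\mc N$, indexed by $(x,t)\in\Z^k\times\Z$, in which each step appears with positive probability. A path $\gamma(a),\dots,\gamma(b)$ is \emph{open} if $\gamma(t+1)-\gamma(t)\in\omega_{\gamma(t),t}$ for $a\le t<b$. We view a path as a set of space-time points and call $b-a$ its \emph{duration}. We write $X\to Y$ if an open path leads from $X$ to $Y$, and $o$ for the origin.

Oriented site percolation on $\Z^d$ with parameter $q$ is an example with $k=d-1$. Identify $x\in\Z^d$ with $((x_1,\dots,x_{d-1}),x_1+\dots+x_d)$, take $\mc N=\{o,e_1,\dots,e_k\}$, and let $\omega_{x,t}$ equal $\mc N$ with probability $q$ and $\varnothing$ otherwise. (The last site of an open path need not be occupied, which has no effect on what follows.) Its critical parameter is denoted by $p_\dagger(d)$. The contact process on $\Z^k$ is the continuous-time analogue. Arrows occur at rate $\lambda$ along each directed edge, recovery marks occur at rate $1$ at each site, and an open path moves forward in time, jumps only along arrows and avoids the marks.

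Let $\xi_t$ be the set of sites reached at time $t$ from $o$, and $\bar\xi_t$ the set reached from $\Z^k\times\{0\}$. When either model is supercritical it satisfies the following shape theorem \cite{DG,BG,Dur91,HSz}. There is a compact convex set $U\subset\R^k$ with non-empty interior such that, for each neighbourhood $U^+$ of $U$ and each compact $U^-\subset\inte U$, almost surely on the event of survival,
\begin{equation}\label{shape}
\xi_t\subset tU^+\quad\text{and}\quad \xi_t\cap tU^-=\bar\xi_t\cap tU^-\qquad\text{for all large }t.
\end{equation}

The set $U$ is produced by subadditivity, which gives no information about the regularity of its boundary. The same difficulty is well known in first passage percolation (see \cite{ADH}). There, Durrett and Liggett \cite{DL} found flat edges caused by oriented percolation, and Marchand \cite{Mar} located them exactly in the plane. Damron and Hochman \cite{DH} gave the first non-polygonal examples, and Auffinger and Damron \cite{AD} proved differentiability at the ends of the flat edges. A recent preprint \cite{OA} proves differentiability in the plane for Gamma weights, and strict convexity for exponential weights. The latter case is the planar contact process without recoveries. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted the differentiability argument to planar last passage percolation with general weights. These results concern passage times in media where paths do not die. As far as we know, it has remained open whether the shape $U$ in \eqref{shape} can be a polytope.

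A point $u\in\partial U$ is a \emph{vertex} if the normals to the supporting hyperplanes of $U$ at $u$ span $\R^k$. When $k=2$, a vertex is a corner. Our main result is the following.

\begin{THM}\label{thm:main}
Let $k\ge2$. Let $U$ be the limit shape of the supercritical contact process on $\Z^k$, or of oriented site percolation on $\Z^{k+1}$ with $p_\dagger(k+1)<q<1$. Then $U$ has no vertex. Consequently:
\begin{itemize}
\item[(a)] if $k=2$ then $\partial U$ is a $C^1$ curve;
\item[(b)] no extreme point of $U$ is isolated among the extreme points, and in particular $U$ is not a polytope;
\item[(c)] for the contact process, $\partial U$ is differentiable where it meets the coordinate axes and the main diagonals.
\end{itemize}
\end{THM}

We deduce this from a general statement. Given a compact convex set $U\subset\R^k$ with non-empty interior, let $K=\{(tv,t):t\ge0,\ v\in U\}$. Let $\|\cdot\|$ be the supremum norm on $\R^{k+1}$, and $\dist$ the associated distance. We say that a model \emph{has shape} $U$ if the following hold.
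\begin{itemize}
\item[(S1)] There is $\theta>0$ such that, for every $n$, the origin is the initial point of an open path of duration $n$ with probability at least $\theta$, and is the final point of one with probability at least $\theta$.
\item[(S2)] Let $W\subset\inte K$ be compact and $\vep>0$. As $n\to\infty$, uniformly in points $X\in nW$, the probability that $o$ begins an open path of duration at least $\vep n$, that $X$ ends one, and that $o\not\to X$, tends to $0$.
\item[(S3)] For each $\vep>0$, $\P(o\to X)\to0$ as $\|X\|\to\infty$ with $\dist(X,K)\ge\vep\|X\|$.
\end{itemize}

\begin{THM}\label{thm:general}
Let $k\ge2$. If an oriented environment has shape $U$, then every vertex $u$ of $U$ is a step with $\P(u\in\omega_{o,0})=1$. If the contact process has shape $U$, then $U$ has no vertex.
\end{THM}

No monotonicity or symmetry is assumed here. The exception is needed, since $U=\conv\mc N$ when all steps are always available.

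Our starting point was the half-orthant model on $\Z^d$. Each site is independently a \emph{half site}, with arrows to $x+e_i$ for $i\in[d]=\{1,\dots,d\}$, with probability $p$. Otherwise, with probability $q=1-p$, it is a \emph{full site}, with arrows to all $2d$ neighbours. Let $T_v$ be the least number of arrows in a path from $o$ to $v$. Beaton, Holmes and Huang \cite[Theorems 1 and 2(a)]{BHH} proved that $T_{nv}/n\to\zeta_p(v)$ almost surely for $v\in\Z^d$, where $\zeta_p$ extends to a continuous, positively homogeneous function on $\R^d$. Their hypothesis is
\begin{equation}\label{range}
q>\min\{1-p_c(2),\,p_*(d)\},
\end{equation}
where $p_c(2)$ is the critical point of the planar half-orthant model and $p_*(d)$ is that of site percolation on $\Z^d$. The flat regions seen in their simulations form the cone
\[
\mc S_p=\{v\in\R^d:\zeta_p(v)=\|v\|_1\}.
\]
They showed in \cite[Theorem 2(c)]{BHH} that $\mc S_p$ contains two families of directions:
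\begin{itemize}
\item[(F1)] those $v$ whose negative coordinates have absolute values summing to at most $q\|v\|_1$;
\item[(F2)] if $q>p_\dagger(d)$, those in the cone of oriented site percolation with parameter $q$, in any of the $2^d$ orientations.
\end{itemize}
They ask in \cite[Open Problem 2]{BHH} whether there are any others.

For $J\subset[d]$ let $Q_J$ be the closed orthant in which the coordinates in $J$ are non-positive and the rest are non-negative. Keeping only the arrows $-e_j$, $j\in J$, and $e_i$, $i\notin J$, gives an oriented environment. If $J\ne[d]$, it has a shape by Lemma \ref{lem:free} below. If $J=[d]$, it is oriented site percolation. Let $K_J\subset Q_J$ be the corresponding cone in the original coordinates, with $K_{[d]}=\{o\}$ when $q<p_\dagger(d)$. Put $F_J=\{v\in K_J:\|v\|_1=1\}$, which we regard as a subset of a hyperplane.

\begin{THM}\label{thm:flat}
Let $d\ge2$ and let $p\in(0,1)$ satisfy \eqref{range}. In (a) and (b), exclude the case where $J=[d]$ and $q=p_\dagger(d)$.
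\begin{itemize}
\item[(a)] $\mc S_p\cap Q_J=K_J$ for each $J\subset[d]$.
\item[(b)] Suppose that $d\ge3$, $J\ne\varnothing$ and $F_J\neq\varnothing$. Then the vertices of $F_J$ are exactly the points $e_i$, $i\notin J$, and $F_J$ is not a polytope. If $d=3$, its boundary is $C^1$ away from these points.
\item[(c)] If $d=2$ and $q\ne p_\dagger(2)$, then (F1) and (F2) exhaust $\mc S_p$. If $d\ge3$, then $\mc S_p$ contains a non-empty open set of directions belonging to neither family.
\end{itemize}
\end{THM}

Part (a) is an analogue, in all dimensions, of Marchand's theorem.

Here is the idea behind Theorem \ref{thm:general}. At a vertex $u$, consider a tube of width $s$ around the line of velocity $u$. There is a linear functional $\ell$ which cannot decrease at a linear rate along open paths, and which allows a path to move to a disjoint parallel tube while $\ell$ increases by a negligible amount. Suppose that, with probability bounded below, two \emph{given} points of the tube were joined by a path on which $\ell$ falls by order $s$. Trying this in one tube after another would produce paths that leave $K$. On the other hand, on some time scale such a fall begins to occur \emph{somewhere} in the tube. On all shorter time scales, the fact that $u\in U$ forces the existence of paths on which $\ell$ hardly increases. These paths link the fall to two given points, which is a contradiction. The path counting in Lemma \ref{lem:highway} follows the skeleton arguments of Kesten \cite{Kes} and Alexander \cite{Ale}, and Lemma \ref{lem:nogain} ends with a standard block comparison. We do not use the results of \cite{OA,JRS}.

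Section \ref{sec:open} lists questions that we leave unresolved. Theorems \ref{thm:general} and \ref{thm:main} are proved in Section \ref{sec:main}, and Theorem \ref{thm:flat} in Section \ref{sec:flat}.

\section{Open problems}\label{sec:open}

When $k\ge3$ a convex body can have ridges without having vertices, and we do not exclude ridges. At a ridge the tube becomes a slab, and we have no substitute for Lemma \ref{lem:anchor}.

\begin{OP}
Is $\partial U$ differentiable everywhere when $k\ge3$? Is the shape of the contact process strictly convex?
\end{OP}

For large $p$ the cluster of the origin in the half-orthant model is asymptotically a cone \cite{HS}. Its paths may move backwards in time, so Lemma \ref{lem:graft} does not apply.

\begin{OP}
Prove that the cross-section of this cone has no vertex when $d\ge3$ and $p<1$.
\end{OP}

The last question concerns the case omitted from Theorem \ref{thm:flat}.

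\begin{OP}
Determine $\mc S_p\cap Q_{[d]}$ when $d\ge3$ and $q=p_\dagger(d)$.
\end{OP}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:main}

Throughout this section the model has shape $U$. For $X\in\R^{k+1}$, let $t(X)$ be its time coordinate and $[X]\in\Z^{k+1}$ its coordinatewise integer part. We use the same notation for integer parts in $\R^k$. The \emph{displacement} $\Delta(\gamma)$ of a path is its final point minus its initial point. For a family $\Gamma$ of paths, $\P(\Gamma)$ is the probability that it has an open member.

For the contact process we take paths to be right-continuous, and require their initial and final times to be dyadic rationals. Whenever an earliest or latest time is selected, we first restrict to multiples of $2^{-j}$ and then let $j\to\infty$. The resulting bounds pass to the limit by monotone convergence. With this convention the same proof covers discrete and continuous time.

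\subsection{Preliminaries}

This subsection is valid for all $k\ge1$. If $\vep$ is small, the two paths in (S2) can be taken to occupy disjoint time intervals. Hence (S1) and (S2) give, for compact $W\subset\inte K$,
\begin{equation}\label{inside}
\liminf_{n\to\infty}\ \inf_{X\in nW}\P(o\to X)\ge\theta^2 .
\end{equation}

\begin{LEM}\label{lem:graft}
Let $\Gamma,\Gamma_1,\dots,\Gamma_n$ be families of paths in a bounded set.
\begin{itemize}
\item[(a)] For each initial point $X$ of a member of $\Gamma$, let $\Gamma^-_X$ be a family of paths ending at $X$. For each final point $Y$, let $\Gamma^+_Y$ be a family of paths starting at $Y$. Suppose that all of these families have probability at least $c$. Then with probability at least $c^2\P(\Gamma)$ there is an open concatenation $\gamma^-\gamma\gamma^+$, where $\gamma\in\Gamma$ runs from some $X$ to some $Y$, $\gamma^-\in\Gamma^-_X$ and $\gamma^+\in\Gamma^+_Y$.
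\item[(b)] The probability that there are open $\gamma_j\in\Gamma_j$, each ending no later than the next one begins, is at most $\prod_j\P(\Gamma_j)$.
\end{itemize}
\end{LEM}

\begin{proof}
(a) Among the initial points of open members of $\Gamma$, choose $X$ with the latest time, breaking ties by a fixed rule. The event that a given point is chosen is independent of the environment before its time. So an open concatenation $\gamma^-\gamma$ exists with probability at least $c\P(\Gamma)$. Among the final points of such concatenations, choose $Y$ with the earliest time. The environment after that time is independent of this choice, which gives the second factor $c$.

(b) Condition on the earliest final time of an open member of $\Gamma_1$. The remaining paths lie in the environment after this time, which is independent of the conditioning. Now use induction.
\end{proof}

\begin{LEM}\label{lem:cone}
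Fix $M,\vep>0$. With probability tending to $1$ as $n\to\infty$, the following holds for every open path of duration at most $Mn$ that meets $[-Mn,Mn]^{k+1}$: each of its subpaths has displacement within distance $\vep n$ of $K$.
\end{LEM}

\begin{proof}
First consider paths contained in $\Lambda=[-M'n,M'n]^{k+1}$, with $M'$ fixed. Suppose that, along a subsequence and with probability bounded below, some open path in $\Lambda$ has $\dist(\Delta,K)>\vep n$. Choose $V\in\inte K$ with $\|V\|\le\vep/10$. Choose $\rho\le\vep/10$ so that the closed ball of radius $2\rho$ about $V$ lies in $\inte K$.

Cover $\Lambda$ by a bounded number of balls of radius $\rho n$ centred at lattice points. For two of the centres $X,Y$, with probability bounded below, such a path starts within $\rho n$ of $X$ and ends within $\rho n$ of $Y$. By \eqref{inside} and Lemma \ref{lem:graft}(a), the probability that $X-[nV]\to Y+[nV]$ is bounded below. But $Y-X+2[nV]$ has norm $O(n)$ and is at distance at least $\vep n/2$ from $K$. This contradicts (S3).

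Now take $M'$ large. A path as in the statement that leaves $\Lambda$ has a subpath inside $\Lambda$ with duration at most $Mn$ and spatial displacement at least $(M'-M)n-O(1)$. Since $U$ is bounded, this subpath has $\dist(\Delta,K)>\vep n$. So with probability tending to $1$ no such path leaves $\Lambda$.
\end{proof}

\subsection{Coordinates at a vertex}

From now until the end of Section \ref{sec:conclusion}, assume that $k\ge2$ and that $u$ is a vertex of $U$. The linear functionals on $\R^{k+1}$ that vanish at $(u,1)$ form a $k$-dimensional space. Let $N$ be the closed convex cone of those that are non-negative on $K$. It spans this space because $u$ is a vertex, and it contains no line because $K$ has interior points. So $N$ is generated by its extreme rays. These lie in $\partial N$, since $k\ge2$. We may therefore fix a basis $\ell_1,\dots,\ell_k\in\partial N$. Put
\[
|X|=\max_j|\ell_j(X)|,\qquad R=\max_{v\in U}|(v,1)|.
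\]
The seminorm $|\cdot|$ measures distance from the line $\R(u,1)$. For each $i$ we have $\ell_i\ge0$ on $K$, and
\begin{equation}\label{sideways}
\inf\{\ell_i(Z):Z\in K,\ |Z|=1\}=0 .
\end{equation}
Indeed, if the infimum were positive then every small perturbation of $\ell_i$ in the span of $\ell_1,\dots,\ell_k$ would lie in $N$.

The \emph{width} of a path $\gamma$ with initial point $X$ is $\sup_{Y\in\gamma}|Y-X|$. For $G\in\Z^{k+1}$ let
\[
\tau_b(G)=\P(o\to G\text{ by an open path of width at most }b).
\]
Fix $M,\vep>0$. With probability tending to $1$ as $s\to\infty$, every open path of duration at most $Ms$ that meets $[-Ms,Ms]^{k+1}$ satisfies
\begin{equation}\label{width}
\wid(\gamma)\le|\Delta(\gamma)|+\vep s,\qquad |\Delta(\gamma)|\le R\,t(\Delta(\gamma))+\vep s .
\end{equation}
Both bounds come from Lemma \ref{lem:cone}. For the first, if $\gamma$ runs from $X$ through $Y$ to $X'$, then $\ell_j(Y-X)\ge-\vep s$ and $\ell_j(X'-Y)\ge-\vep s$ for all $j$.

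The next lemma turns paths with unspecified endpoints into paths between given points. Write $r_s=\lfloor s/(100R)\rfloor$.

\begin{LEM}\label{lem:anchor}
For $B,c>0$ there is $c'>0$ such that the following holds for all large $s$, all integers $T\ge1$, all $\beta\in\R$ and all $i$. Suppose that with probability at least $c$ the tube $\{|X|\le Bs\}$ contains an open path that starts at a time in $[-1,1]$, ends at a time in $[T-1,T+1]$, and has $\ell_i(\Delta)\le\beta$. Then there is $G\in\Z^{k+1}$ with
\[
t(G)=T+2r_s,\qquad \ell_i(G)\le\beta+s/20,\qquad \tau_{(2B+1)s}(G)\ge c' .
\]
\end{LEM}

\begin{proof}
Fix $w\in\inte U$, and $\rho>0$ such that the closed ball of radius $2\rho$ about $(w,1)$ lies in $\inte K$. Put $h=([r_sw],r_s)$. The two parts of the tube in which the path may start and end have diameter $O(s)$. They are covered by a bounded number of balls of radius $\rho r_s$, centred at lattice points with times $0$ and $T$ respectively. So there are such centres $X,Y$ for which, with probability at least some $c_1=c_1(B,c)>0$, a path as in the statement starts within $\rho r_s$ of $X$ and ends within $\rho r_s$ of $Y$.

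By \eqref{inside} and \eqref{width}, the point $X-h$ is joined to any given one of these initial points by an open path of width at most $s/50$ with probability at least $\theta^2/2$. The same holds for joining any given final point to $Y+h$. Apply Lemma \ref{lem:graft}(a), and take $G=Y-X+2h$ and $c'=c_1\theta^4/4$.
\end{proof}

\subsection{A fall between given points is unlikely}

\begin{LEM}\label{lem:nogain}
For $B>0$ and $c\in(0,1)$ there is $M$ such that, for all large $s$ and all $i$, no $G\in\Z^{k+1}$ satisfies
\[
t(G)\ge Ms,\qquad \ell_i(G)\le-s/2,\qquad \tau_{Bs}(G)\ge c .
\]
\end{LEM}

\begin{proof}
Fix $i$. We suppose that such a $G$ exists and build open paths that leave $K$. Note that $|G|\le Bs$.

\medskip\noindent\emph{Constants.}
There is $\kappa>0$ with the following property. Suppose that sites of $\Z^2$ are good with probability at least $1-5\kappa$, with range of dependence at most $20$. Then the probability of a path of good sites from $(0,0)$ to $(2n,n)$, with steps $(1,0)$ and $(1,1)$, is bounded below in $n$. This follows from the domination theorem of \cite{LSS} and the corresponding fact for independent oriented percolation \cite{Dur84}.

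Choose $m$ with $(1-c\theta^2/2)^m\le\kappa$. By \eqref{sideways}, choose $Z\in K$ with
\[
|Z|=2B+6,\qquad \ell_i(Z)\le 1/(100m).
\]
Choose $V\in\inte K$ with $|V|\le1/100$. Choose $\rho>0$ so that the closed ball of radius $3\rho$ about $V$ lies in $\inte K$, and so that $\|X\|\le\rho$ implies $|X|\le1/100$. Let $\vep=\min\{\rho/(6m),1/(2R)\}$ and $r=\lceil\vep s\rceil$. Finally put
\[
E=s(mZ+2V),\qquad O_{a,b}=aE+bG\quad\text{for }(a,b)\in\Z^2 .
\]
Then $|E|\ge(2B+5)s\ge2|G|$. We choose $M$ so that $t(G)\ge t(E)+2\rho s$.

\medskip\noindent\emph{Good sites.}
Call a point a \emph{source} if it begins an open path of duration $r$ and width at most $s$, and a \emph{sink} if it ends one. By (S1) and \eqref{width}, each has probability at least $\theta-o(1)$.

The \emph{candidates} for $(a,b)$ are the $m$ points $[O_{a,b}]+(o,3rj)$, $0\le j<m$. They lie within distance $\rho s$ of $O_{a,b}$. Let $P_{a,b}$ be the first candidate that is both a source and a sink. The time intervals involved are disjoint, so $P_{a,b}$ exists with probability at least $1-\kappa$.

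The \emph{stations} of $(a,b)$ are the points $X_j=[O_{a,b}+s(V+jZ)]$, $1\le j\le m$. Station $X_j$ \emph{succeeds} if $X_j$ is a sink, $X_j+G$ is a source, and $X_j\to X_j+G$ by an open path of width at most $Bs$. These three events involve disjoint time intervals, so success has probability at least $c\theta^2/2$. It is determined by the tube $\{Y:|Y-X_j|\le(B+2)s\}$. By the choice of $|Z|$, these $m$ tubes are separated by a distance of order $s$. Hence some station succeeds with probability at least $1-\kappa$.

The \emph{links} of $(a,b)$ are the ordered pairs $(X,Y)$ of the following three kinds:
\begin{itemize}
\item a candidate for $(a,b)$ and a candidate for $(a+1,b)$;
\item a candidate for $(a,b)$ and a station $X_j$;
\item a point $X_j+G$ and a candidate for $(a+1,b+1)$.
\end{itemize}
In these cases $(Y-X)/s$ is within $3\rho$ of $2V+mZ$, $V+jZ$ and $V+(m-j)Z$ respectively. Since $K$ is a convex cone, $(Y-X)/s$ lies in a fixed compact subset of $\inte K$. A link \emph{fails} if $X$ is a source and $Y$ is a sink, but no open path of width at most $|Y-X|+s$ leads from $X$ to $Y$. There are $3m^2$ links. By (S2) and \eqref{width}, the probability that any of them fails tends to $0$ as $s\to\infty$.

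Call $(a,b)$ \emph{good} if $P_{a,b}$, $P_{a+1,b}$ and $P_{a+1,b+1}$ exist, some station succeeds, and no link fails. For large $s$ this has probability at least $1-5\kappa$. If $(a,b)$ is good then
\[
P_{a,b}\to P_{a+1,b}\qquad\text{and}\qquad P_{a,b}\to P_{a+1,b+1},
\]
the second connection passing through a successful station.

\medskip\noindent\emph{Dependence.}
Whether $(a,b)$ is good is determined by the environment in
\[
\{Y:\ |Y-O_{a,b}|\le3|E|,\ \ -t(G)\le t(Y-O_{a,b})\le2t(G)\}.
\]
Suppose that the regions of $(a,b)$ and $(a+\alpha,b+\beta)$ meet. Then $|\alpha E+\beta G|\le6|E|$ and $|\alpha t(E)+\beta t(G)|\le3t(G)$. As $|G|\le|E|/2$ and $t(E)\le t(G)$, this gives $|\alpha|\le6+|\beta|/2$ and $|\beta|\le3+|\alpha|$. Thus $|\alpha|\le15$ and $|\beta|\le18$.

\medskip\noindent\emph{Conclusion.}
Keep $s$ fixed and large, and let $n\to\infty$. With probability bounded below, $P_{0,0}\to P_{2n,n}$. The displacement of this connection is $n(2E+G)+O(1)$. However,
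\[
\ell_i(2E+G)\le s\Big(\frac{2}{100}+\frac{4}{100}-\frac12\Big)<0,
\]
so $2E+G\notin K$. This contradicts Lemma \ref{lem:cone}.
\end{proof}

\subsection{Falls or level crossings}

Fix an integer $A\ge250k$. Call a path a \emph{fall} if it has width at most $(A+1)s$ and $\ell_j(\Delta)\le-s$ for some $j$. We use two events.
\begin{itemize}
\item $\mc D(s,T)$: there is an open fall within the time interval $[0,T]$ whose initial point satisfies $|X|\le s$.
\item $\mc H_i(s,T)$: there is an open path from time $0$ to time $T$, of width at most $(A+1)s$, whose initial point satisfies $|X|\le s$, and which has $\ell_i(\Delta)\le s/10$.
\end{itemize}

\begin{LEM}\label{lem:highway}
There is $\eta=\eta(k,A)\in(0,1)$ such that for all large $s$, all integers $T\ge1$ and all $i$,
\[
\max\{\P(\mc D(s,T)),\,\P(\mc H_i(s,T))\}>\eta .
\]
\end{LEM}

\begin{proof}
Let $b=2(2A+3)^k$, and choose $\eta$ with $2b(2\eta)^{1/280}\le1/2$. Suppose that both probabilities are at most $\eta$.

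\medskip\noindent\emph{Cutting a path.}
Take an open path from $o$ of duration $n_0T$, and cut it into consecutive pieces as follows. A piece is stopped as soon as its displacement has $\min_j\ell_j(\Delta)<-s$ or $|\Delta|>As$, or when the time reaches the next multiple of $T$. For the contact process, in the first two cases we stop at a dyadic time immediately afterwards at which the inequality holds. Steps are bounded, so for large $s$ each piece has width at most $(A+1)s$ and satisfies $\ell_j(\Delta)\ge-2s$ for all $j$. The number $n$ of pieces is finite and at least $n_0$.

Give each piece the first of the following types that applies:
\begin{itemize}
\item[D:] it is a fall;
\item[E:] it has $|\Delta|>As$;
\item[P:] its duration is less than $T$;
\item[C:] it has $\ell_i(\Delta)\le s/10$;
\item[F:] none of the above.
\end{itemize}
Let $n_D,\dots,n_F$ count the pieces of each type. A piece of type P ends at a multiple of $T$ but does not start at one. It is therefore preceded by a piece of type D or E, and so $n_P\le n_D+n_E$.

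\medskip\noindent\emph{A deterministic bound.}
Let $\phi=\ell_i+\frac1{40k}\sum_j\ell_j$. Every piece has $\phi(\Delta)\ge-3s$. A piece of type F has $\phi(\Delta)\ge s/10-s/20=s/20$. A piece of type E has $\ell_j(\Delta)>As$ for some $j$, so
\[
\phi(\Delta)\ge-2s+\frac{A-2k}{40k}\,s\ge4s .
\]
Sum over the pieces, and use $n_P\le n_D+n_E$ and $n\le2n_D+2n_E+n_C+n_F$. The whole path then satisfies
\begin{equation}\label{potential}
\frac{\phi(\Delta)}{s}\ \ge\ n_E+\frac{n_F}{20}-6n_D-3n_C\ \ge\ \frac n{20}-7(n_D+n_C).
\end{equation}

\medskip\noindent\emph{Counting.}
Label a piece with initial point $X$ by the integers $\lfloor t(X)/T\rfloor$ and $\lfloor\ell_j(X)/s\rfloor$, $j\le k$. Given one label, there are at most $b$ possibilities for the next. Given a label, there is a lattice point $X_0$ at the start of its time interval such that $|X-X_0|\le s$ for all points $X$ with that label. By translation invariance, the family of possible pieces of type D or C with a given label therefore has probability at most $2\eta$.

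Sum over the label sequence and over the set of pieces of type D or C, and apply Lemma \ref{lem:graft}(b). The probability that some open path from $o$ has $n$ pieces with $n_D+n_C\ge n/280$ is at most
\[
b^n2^n(2\eta)^{n/280}\le2^{-n}.
\]
By \eqref{potential}, with probability at least $1-2^{1-n_0}$, every open path from $o$ of duration $n_0T$ has $\phi(\Delta)\ge n_0s/40$.

Since $\phi(u,1)=0$, there is $v\in\inte U$ with $\phi(v,1)<s/(80T)$. By \eqref{inside}, for large $n_0$ there is an open path from $o$ to $([n_0Tv],n_0T)$ with probability at least $\theta^2/2$. Such a path has $\phi(\Delta)\le n_0s/80+O(1)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}\label{sec:conclusion}

Suppose that $u$ is a vertex. In the case of an oriented environment, suppose also that $u$ is not an almost surely available step.

\medskip\noindent\emph{Falls are possible.}
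We first find $a\in\Z^k$ and $j$ such that $\ell_j(a,1)<0$ and paths of velocity $a$ are open with positive probability. For the contact process any lattice vector $a$ with $\ell_1(a,1)<0$ will do.

For an oriented environment, \eqref{inside} gives $u\in\conv\mc N$. Suppose that $u$ is an extreme point of $\conv\mc N$. Then $u\in\mc N$ and $\alpha=\P(u\in\omega_{o,0})<1$. A path of duration $n$ with mean velocity within $\vep$ of $u$ has at most $C\vep n$ steps different from $u$. The number of such paths from $o$ is at most $e^{h(\vep)n}$, where $h(\vep)\to0$ as $\vep\to0$. Each is open with probability at most $\alpha^{(1-C\vep)n}$. For small $\vep$ this contradicts \eqref{inside}.

So $u$ is a convex combination, with positive coefficients, of steps $a\ne u$. Each of these has $|(a,1)|>0$, while $\ell_j(u,1)=0$ for all $j$. Hence $\ell_j(a,1)<0$ for one of these steps and some $j$.

Fix an integer $A\ge\max\{250k,\ 2|(a,1)|/|\ell_j(a,1)|\}$, and let $\eta$ be as in Lemma \ref{lem:highway}. For large $s$, a path of velocity $a$ and suitable duration is a fall. Independent trials in disjoint time intervals show that $\P(\mc D(s,T))\to1$ as $T\to\infty$. On the other hand, the displacement of a fall is at distance of order at least $s$ from $K$. So Lemma \ref{lem:cone} gives $\P(\mc D(s,Ms))\to0$ as $s\to\infty$, for every $M$. Therefore
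\[
L=L(s)=\max\{T\in\Z_+:\P(\mc D(s,T))\le\eta\}
\]
is finite, and $L/s\to\infty$.

\medskip\noindent\emph{Reaching a fall from a given point.}
Since $\P(\mc D(s,L+1))>\eta$, there is an index $i=i(s)$ with the following property. The family $\Gamma$ of falls in the definition of $\mc D(s,L+1)$ that satisfy $\ell_i(\Delta)\le-s$ has $\P(\Gamma)\ge\eta/k$.

For each integer $T\in[1,L]$ we have $\P(\mc D(s,T))\le\eta$, so $\P(\mc H_i(s,T))>\eta$ by Lemma \ref{lem:highway}. Lemma \ref{lem:anchor}, with $B=A+2$, provides $G_T\in\Z^{k+1}$ such that
\[
t(G_T)=T+2r_s,\qquad \ell_i(G_T)\le3s/20,\qquad \tau_{(2A+5)s}(G_T)\ge c_1 .
\]
Here $c_1>0$ depends on neither $s$ nor $T$.

To a possible initial point $X$ of a member of $\Gamma$, assign an integer $T\in[1,L]$ with $|T-t(X)|\le1$. Let $\Gamma^-_X$ consist of the paths from $X-G_T$ to $X$ of width at most $(2A+5)s$. To a possible final point $Y$, assign an integer $T'\in[1,L]$ with $|T'-(L+1-t(Y))|\le1$. Let $\Gamma^+_Y$ consist of the paths from $Y$ to $Y+G_{T'}$ of width at most $(2A+5)s$.

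By Lemma \ref{lem:graft}(a), with probability at least $c_1^2\eta/k$ there is an open path in the tube $\{|X|\le(5A+12)s\}$ that starts within one unit of time $-2r_s$, ends within one unit of time $L+1+2r_s$, and has
\[
\ell_i(\Delta)\le-s+2\cdot\frac{3s}{20}=-\frac{7s}{10}.
\]
Translate by the lattice vector $([2r_su],2r_s)$ and apply Lemma \ref{lem:anchor} once more. We obtain $G\in\Z^{k+1}$ with
\[
t(G)\ge L,\qquad \ell_i(G)\le-s/2,\qquad \tau_{Bs}(G)\ge c,
\]
where $B$ and $c>0$ do not depend on $s$. Since $L/s\to\infty$, this contradicts Lemma \ref{lem:nogain} for large $s$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We check (S1)--(S3), in an argument valid for all $k\ge1$. Condition (S1) follows from survival and time reversal. For (S2), the event that $o$ begins an open path of duration at least $\vep n$ differs from survival by an event of probability $o(1)$. Similarly, for $X=(x,t)\in nW$, the event that $X$ ends such a path differs from $\{x\in\bar\xi_t\}$ by an event of probability $o(1)$, uniformly in $X$. So (S2) follows from the second part of \eqref{shape}. The first part of \eqref{shape} shows that, almost surely, the points $X$ reachable from $o$ with $\dist(X,K)\ge\vep\|X\|$ form a bounded set. This gives (S3). When $q<1$ no step of oriented percolation is almost surely available, so Theorem \ref{thm:general} shows that $U$ has no vertex.

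(a) A planar convex body with a unique supporting line at every boundary point has a $C^1$ boundary.

(b) Suppose that $u$ is an isolated extreme point. Then $U=\conv(\{u\}\cup F)$, where $F$ is the convex hull of the closure of the set of other extreme points. The set $F$ is compact, and $u\notin F$ because $u$ is extreme. The hyperplanes strictly separating $u$ from $F$ have an open set of normals, so $u$ is a vertex.

(c) Let $u\in\partial U$ lie on an axis or a main diagonal. By symmetry $o\in\inte U$. The set
\[
\{y\in\R^k:\ y\cdot u=1\text{ and }y\cdot v\le1\text{ for all }v\in U\}
\]
is invariant under the lattice symmetries that fix $u$, and these act irreducibly on $u^\perp$. So this set is either a single point or has dimension $k-1$. The latter would make $u$ a vertex. \qed

\section{The flat regions of the half-orthant model}\label{sec:flat}

Let $J\ne[d]$. Reflect the coordinates in $J$, and permute coordinates so that $d\notin J$. With the identification used for oriented percolation, the oriented environment associated with $J$ then has $\mc N=\{o,e_1,\dots,e_k\}$, where $k=d-1$, and the step $o$ is always available.

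\begin{LEM}\label{lem:free}
An oriented environment with $\mc N=\{o,e_1,\dots,e_k\}$ and $\P(o\in\omega_{o,0})=1$ has a shape.
\end{LEM}

\begin{proof}
Condition (S1) is clear. For $y\in\Z_+^k$ let $S(y)$ be the first time $t$ with $o\to(y,t)$. Then $o\to(y,t)$ if and only if $t\ge S(y)$. By the strong Markov property,
\begin{equation}\label{sub}
S(y+y')\le S(y)+S'(y'),
\end{equation}
where $S'(y')$ is a copy of $S(y')$ independent of $S(y)$. Each $S(e_j)$ is geometric, so $\|y\|_1\le\E[S(y)]\le C\|y\|_1$. Hence
\[
\mu(y)=\lim_{n\to\infty}\frac{\E[S(ny)]}{n}=\inf_{n\ge1}\frac{\E[S(ny)]}{n}
\]
exists and is subadditive and homogeneous. It extends to a continuous convex function on $(0,\infty)^k$.

By \eqref{sub} and the law of large numbers, $\E[(S(ny)/n-\mu(y))^+]\to0$. Since $\E[S(ny)]\ge n\mu(y)$, it follows that $S(ny)/n\to\mu(y)$ in $L^1$. Suppose now that $y_n/n\to y\in(0,\infty)^k$. Comparing $y$ with rational points just below and just above it in every coordinate, and using \eqref{sub}, gives $S(y_n)/n\to\mu(y)$ in probability.

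Let $K$ be the closure of $\{(y,t):y\in(0,\infty)^k,\ \mu(y)\le t\}$. The bounds on $\E[S(y)]$ show that its section at $t=1$ is compact and has non-empty interior. The convergence just proved gives (S2).

For (S3), it suffices to consider $X_n=(y_n,t_n)$ with $y_n\in\Z^k_+$ and $X_n/\|X_n\|\to(y,t)\notin K$. Choose $\vep>0$, and a rational $y^+$ strictly above $y$ in every coordinate, so that $(y^+,t+\vep)\notin K$ and $C\|y^+-y\|_1<\vep/2$. By \eqref{sub} and the law of large numbers,
\[
\P(o\to X_n)\le\P\Big(S\big([\|X_n\|y^+]\big)\le\|X_n\|(t+\vep)\Big)+o(1).
\]
The right side tends to $0$ because $\mu(y^+)>t+\vep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(a)]
Call the steps $-e_j$, $j\in J$, and $e_i$, $i\notin J$, \emph{forward}, and the others \emph{backward}. For $v\in\Z^d\cap\inte K_J$, \eqref{inside} shows that $T_{nv}=n\|v\|_1$ with probability bounded below. So $\zeta_p(v)=\|v\|_1$. By homogeneity and continuity, $K_J\subset\mc S_p$.

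For the converse, let $\phi$ be a linear functional with $\phi\ge0$ on $K_J$ and $|\phi(x)|\le\|x\|_1$ for all $x$. Let $\vep\in(0,1)$. Call a path \emph{bad} if it consists of $m$ forward arrows and has $\phi(\Delta)<-\vep m$. Let $\eta_m$ be the probability that a bad path starts in a given cube of side $m$. Then $\eta_m\to0$ by Lemma \ref{lem:cone}. When $J=[d]$ and $q<p_\dagger(d)$, this follows instead from the exponential decay of subcritical oriented percolation \cite{AB}. Fix $m$ with $2\cdot3^d\eta_m^{\vep}\le1/2$.

Cut a self-avoiding path of arrows from $o$ into $j$ pieces of $m$ steps and a remainder of fewer than $m$ steps. Partition $\Z^d$ into cubes of side $m$. There are at most $3^{dj}$ possibilities for the sequence of cubes in which the pieces start. The pieces use arrows from disjoint sets of sites, and the existence of a bad path is an increasing function of the set of full sites. By the BK inequality \cite{BK}, the probability that some such path has at least $\vep j$ bad pieces is at most
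\[
3^{dj}2^j\eta_m^{\vep j}\le2^{-j}.
\]
So almost surely, every sufficiently long self-avoiding path of arrows from $o$ has fewer than $\vep j$ bad pieces.

Apply this to a shortest path from $o$ to $nv$, where $v\in\Z^d\cap Q_J$ is non-zero. This path has $(T_{nv}-n\|v\|_1)/2$ backward steps. A piece that is not bad and has no backward step satisfies $\phi(\Delta)\ge-\vep m$. Every other piece, and the remainder, satisfies $\phi(\Delta)\ge-m$. For large $n$, therefore,
\[
\phi(nv)\ge-2\vep T_{nv}-\frac m2\big(T_{nv}-n\|v\|_1\big)-m .
\]
Dividing by $n$ and letting $n\to\infty$ gives
\[
\phi(v)\ge-2\vep\zeta_p(v)-\frac m2\big(\zeta_p(v)-\|v\|_1\big).
\]
By homogeneity and continuity this holds for all $v\in Q_J$. If $v\in\mc S_p\cap Q_J$, the last term vanishes, and letting $\vep\to0$ gives $\phi(v)\ge0$. As $K_J$ is a closed convex cone and $\phi$ was arbitrary, $v\in K_J$.
\end{proof}

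\begin{proof}[Proof of Theorem \ref{thm:flat}(b)]
The set $F_J$ is an affine image of the shape of an oriented environment with $k=d-1\ge2$. The almost surely available steps correspond to the points $e_i$, $i\notin J$. By Theorem \ref{thm:general}, $F_J$ has no other vertices. These points do belong to $F_J$, and they are vertices of the simplex $\{v\in Q_J:\|v\|_1=1\}$ that contains $F_J$. So they are vertices of $F_J$. There are fewer than $d$ of them, whereas a $(d-1)$-dimensional polytope has at least $d$ vertices. The statement for $d=3$ follows as in Theorem \ref{thm:main}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(c)]
Let $d=2$ and $|J|=1$. In the notation of Lemma \ref{lem:free}, $S(n)$ is a sum of $n$ geometric variables with mean $1/q$, so the shape is $[0,q]$. Thus $K_J$ consists of the directions of (F1) in $Q_J$. The cone $K_\varnothing$ is also covered by (F1), and $K_{\{1,2\}}$ is either trivial or covered by (F2). The claim follows from (a).

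Now let $d\ge3$ and $J=\{1\}$. The directions of (F1) in $Q_J$ form the cone over the polytope
\[
\Pi=\{v\in Q_J:\ \|v\|_1=1,\ |v_1|\le q\},
\]
and $\Pi\subset F_J$ by (a). The point $v_0=-qe_1+pe_2$ is a vertex of $\Pi$. By (b) it is not a vertex of $F_J$. Hence every neighbourhood of $v_0$ contains points of $F_J\setminus\Pi$, and therefore a non-empty relatively open subset of $F_J\setminus\Pi$ lying in the interior of $Q_J$. It remains to show that, when $q>p_\dagger(d)$, the point $v_0$ is outside the closed oriented percolation cone with orientation $Q_J$.

We adapt the device of fixing the exceptional steps used in the proof of \cite[Theorem 2(d)(ii)]{BHH}. Reflect the first coordinate. Consider an open path of oriented site percolation with $n$ steps that ends within $\ell_1$ distance $\vep n$ of $n(qe_1+pe_2)$. It has at most $\vep n$ steps outside $\{e_1,e_2\}$. There are at most $e^{h(\vep)n}$ choices for the times and directions of these steps, where $h(\vep)\to0$ as $\vep\to0$. Fix one choice. The points reachable at time $t$ under this prescription lie on a line parallel to $e_1-e_2$. Let $y_t$ be their largest first coordinate, with $y_t=-\infty$ if there are none.

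At a prescribed time, $y_{t+1}\le y_t$. At any other time, condition on the past.
\begin{itemize}
\item If the leading site is occupied, which has probability $q$, then $y_{t+1}\le y_t+1$.
\item If it and the site immediately behind it on the line are both vacant, which has probability $p^2$, then $y_{t+1}\le y_t-1$.
\item Otherwise $y_{t+1}\le y_t$.
\end{itemize}
So $y_n$ is dominated by a sum of between $(1-\vep)n$ and $n$ i.i.d.\ bounded variables with mean $q-p^2$. By Hoeffding's inequality, $\P(y_n\ge(q-\vep)n)\le e^{-cn}$, with $c>0$ independent of $\vep$ once $\vep$ is small.

Take $\vep$ with $h(\vep)<c$. The probability of reaching any point within $\ell_1$ distance $\vep n$ of $n(qe_1+pe_2)$ in $n$ steps then tends to $0$. By \eqref{inside}, $v_0$ is not in the cone.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108:489--526, 1987.

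\bibitem{Ale} K.~S.~Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25:30--55, 1997.

\bibitem{AD} A.~Auffinger and M.~Damron. Differentiability at the edge of the percolation cone and related results in first-passage percolation. \emph{Probab. Theory Related Fields} 156:193--227, 2013.

\bibitem{ADH} A.~Auffinger, M.~Damron and J.~Hanson. \emph{50 Years of First-Passage Percolation}. University Lecture Series 68, Amer. Math. Soc., 2017.

\bibitem{BHH} N.~Beaton, M.~Holmes and X.~Huang. Chemical distance for the half-orthant model. arXiv:2401.03647, 2024.

\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22:556--569, 1985.

\bibitem{BG} C.~Bezuidenhout and G.~Grimmett. The critical contact process dies out. \emph{Ann. Probab.} 18:1462--1482, 1990.

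\bibitem{DH} M.~Damron and M.~Hochman. Examples of nonpolygonal limit shapes in i.i.d.\ first-passage percolation and infinite coexistence in spatial growth models. \emph{Ann. Appl. Probab.} 23:1074--1085, 2013.

\bibitem{Dur84} R.~Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12:999--1040, 1984.

\bibitem{Dur91} R.~Durrett. The contact process, 1972--1989. In \emph{Mathematics of Random Media}, Lectures in Appl. Math. 27, Amer. Math. Soc., 1991.

\bibitem{DG} R.~Durrett and D.~Griffeath. Contact processes in several dimensions. \emph{Z. Wahrsch. Verw. Gebiete} 59:535--552, 1982.

\bibitem{DL} R.~Durrett and T.~M.~Liggett. The shape of the limit set in Richardson's growth model. \emph{Ann. Probab.} 9:186--193, 1981.

\bibitem{HSz} I.~Hartarsky and R.~Szab\'o. Generalised oriented site percolation. \emph{Markov Process. Related Fields} 28, 2022.

\bibitem{HS} M.~Holmes and T.~S.~Salisbury. A shape theorem for the orthant model. \emph{Ann. Probab.} 49:1237--1256, 2021.

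\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433, 2026.

\bibitem{Kes} H.~Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, 1986.

\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25:71--95, 1997.

\bibitem{Mar} R.~Marchand. Strict inequalities for the time constant in first passage percolation. \emph{Ann. Appl. Probab.} 12:1001--1038, 2002.

\bibitem{OA} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.

\end{thebibliography}

\end{document}
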